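\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Global well-posedness and exponential mixing\\ for the surface quasi-geostrophic equation\\ with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
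\maketitle

\begin{abstract}
This paper concerns the surface quasi-geostrophic (SQG) equation on the two-dimensional torus with dissipation $(-\Delta)^{\alpha/2}$ and additive space-time white noise. The equation is subcritical exactly when $\alpha>4/3$. It has no known explicit invariant measure, and for $\alpha<2$ the $L^2$-norm is supercritical. For every $\alpha\in(4/3,2]$ and every noise intensity we prove that solutions are unique and global, that their moments of all orders are bounded in time, and that their laws converge exponentially fast in total variation to a unique invariant measure. The earlier results known to us provide solutions which are either local in time or non-unique.
\end{abstract}

\tableofcontents

\section{Introduction}

The dissipative SQG equation is a basic model of geophysical fluid dynamics and a standard test case for regularity theory (cf., e.g., Constantin, Majda, \& Tabak~\cite{CMT}). With additive noise it reads
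\begin{equation}\label{eq:sqg}
\partial_t\theta+u\cdot\nabla\theta=-\Lambda^\alpha\theta+\partial_tW,
\qquad u=\nabla^\perp\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{1/2}.
\end{equation}
Without noise the equation is globally well posed for $\alpha\in(1,2]$, because no $L^q$-norm of the solution can increase; cf., e.g., Resnick~\cite{Resnick} and C\'ordoba \& C\'ordoba~\cite{CC}. Global well-posedness and ergodicity for spatially regular noise are due to R\"ockner, Zhu, \& Zhu~\cite{RZZ}.

If $\partial_tW$ is space-time white noise, then the solution is a distribution of regularity just below $\alpha/2-1$ and all of its $L^q$-norms are infinite. The rescaling $\lambda^{\alpha-1}\theta(\lambda^\alpha t,\lambda x)$ multiplies the noise by $\lambda^{3\alpha/2-2}$, so \eqref{eq:sqg} is subcritical precisely for $\alpha>4/3$. Local solutions were constructed by Inahama \& Sawano~\cite{IS} for $\alpha>7/4$ with paracontrolled calculus, and by Forstner \& Saal~\cite{FS} in the subcritical regime with regularity structures. Hofmanov\'a, Luo, Zhu, \& Zhu~\cite{HLZZ} used convex integration to obtain, for $\alpha<3/2$, infinitely many global solutions and infinitely many ergodic stationary solutions. These works leave open whether the unique local solution is global.

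The methods which give global solutions of related singular equations do not answer this question. For the two-dimensional Navier--Stokes equations with space-time white noise, Da Prato \& Debussche~\cite{DPD} use a Gaussian invariant measure. The corresponding Gaussian measure for \eqref{eq:sqg} is built from the $H^{\alpha/2}$-norm, which the SQG nonlinearity does not conserve. Hairer \& Rosati~\cite{HR} dispense with the invariant measure, and Hairer \& Zhao~\cite[Theorems~1.2 and~1.5]{HZ} obtain uniform bounds and mixing if the noise is weak at high frequencies. Both works use that the solution fails to be a function only logarithmically and that an $L^2$-bound excludes blow-up. For \eqref{eq:sqg} with $\alpha<2$ the failure is polynomial, and the $L^q$-norm is subcritical only for $q>2/(\alpha-1)>2$. We also mention the recent a~priori estimates of Ji~\cite{Ji} for singular fractional Burgers equations. We know of no earlier global well-posedness result for \eqref{eq:sqg} with space-time white noise and $\alpha<2$.

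Our starting point is an idea which Jentzen, Salimova, \& Welti~\cite[Propositions~2.6 and~5.6]{JSW} used for numerical approximations of stochastic Burgers equations. They subtract from the solution an Ornstein--Uhlenbeck process with a large artificial mass and compensate for the mass in the equation for the remainder. The subtracted process is then so small that Fernique's theorem controls its contribution to a coercivity estimate. An earlier use of such a mass, for random attractors, is in Crauel \& Flandoli~\cite{CF}.

A constant mass does not suffice for \eqref{eq:sqg}. If $Z$ is the subtracted process and $w$ the remainder, then the transport of $Z$ by the velocity of $w$ is too rough to be tested against $w^{q-1}$, however small $Z$ is. We therefore develop the idea in three ways.
\begin{enumerate}[(a)]
\item Each dyadic block of the noise drives its own Ornstein--Uhlenbeck process with its own large mass. The mass is inserted so that no compensating term appears (Lemma~\ref{lem:mass}).
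\item Each of these processes is transported by the velocity of $w$. This does not affect its $L^p$-bounds, and only a commutator is left in the equation for $w$.
\item The commutator, tested against $w^{q-1}$, contains two increments of $w$. A pointwise estimate for singular integrals shows that the $L^q$-dissipation absorbs it for every even $q$ (Proposition~\ref{prop:comm}). This gives access to subcritical norms.
\end{enumerate}
Linear stochastic objects which depend on a large part of the solution were used by Bringmann \& Cao~\cite{BC} for the Abelian Higgs model. Leaving the low modes of the noise in the remainder, and the form of our Lyapunov function, follow Hairer \& Zhao~\cite{HZ}.

Our general results are Theorems~\ref{thm:main} and~\ref{thm:mix} below. For space-time white noise they take the following form. The spaces $\cC^r$ are the mean-zero H\"older--Besov spaces of Subsection~\ref{sec:notation}.

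\begin{theorem}\label{thm:intro}
Let $\alpha\in(4/3,2]$, $s\in(1-\alpha/2,\min\{\alpha-1,1/2\})$, $\sigma\in(0,\infty)$, and let $W$ be $\sigma$ times a cylindrical Wiener process on the mean-zero functions in $L^2(\T^2)$. Then
\begin{enumerate}[(i)]
\item the map $f\mapsto\nabla^\perp\Lambda^{-1}f\cdot\nabla f$ extends from smooth functions to a continuous map $\mathcal N\colon\cC^{-s}\to\cC^{-1-2s}$,
\item for every $\phi\in\cC^{-s}$ there is a unique adapted process $\theta^\phi$ with paths in $C([0,\infty);\cC^{-s})$ such that almost surely, for all $t\ge0$,
\[
\theta^\phi_t=e^{-t\Lambda^\alpha}\phi-\int_0^te^{-(t-r)\Lambda^\alpha}\mathcal N(\theta^\phi_r)\,dr+\int_0^te^{-(t-r)\Lambda^\alpha}dW_r,
\]
\item for all $\phi\in\cC^{-s}$ and $r\in(0,\infty)$ we have $\sup_{t\ge0}\E\|\theta^\phi_t\|_{-s}^r<\infty$, and
\item the equation has exactly one invariant probability measure $\mu$ on $\cC^{-s}$, and there is $c>0$ such that for all $\phi\in\cC^{-s}$
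\[
\sup_{t\ge0}\,e^{ct}\,\|\operatorname{Law}(\theta^\phi_t)-\mu\|_{\mathrm{TV}}<\infty.
\]
\end{enumerate}
\end{theorem}

No smallness of $\sigma$ is assumed, so a rescaling covers every positive viscosity. The process $\theta^\phi$ is the limit, without renormalisation, of the classical solutions with smoothed noise and smoothed datum (Theorem~\ref{thm:main}(iii)). There is no conflict with the non-uniqueness in~\cite{HLZZ}, where solutions are sought at spatial regularity about $-1/2$. The exceptional null set in (ii) may depend on $\phi$, and we make no claim for $\alpha\le4/3$.

Section~\ref{sec:apriori} proves a~priori bounds for an approximating system. Section~\ref{sec:main} combines them with a pathwise convergence result and obtains global solutions. Section~\ref{sec:long} treats invariant measures and mixing. Section~\ref{sec:examples} applies the results to SQG equations and proves Theorem~\ref{thm:intro}.

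\subsection{Notation}\label{sec:notation}

The torus $\T^2=\R^2/(2\pi\Z)^2$ carries its normalised Lebesgue measure. Functions on $\T^2$ are identified with periodic functions on $\R^2$. Convolutions and integrals in the variable $y$ are taken over $\R^2$, and $\delta_yf(x)=f(x+y)-f(x)$. We write $(e_k)_{k\in\Z^2\setminus\{0\}}$ for the real trigonometric orthonormal basis of the mean-zero functions, so that $\Lambda e_k=|k|e_k$ and $|e_k|\le\sqrt2$. For probability measures we put $\|\mu-\nu\|_{\mathrm{TV}}=\sup_D|\mu(D)-\nu(D)|$.

Fix a smooth, radial, radially nonincreasing function $\psi$ with $\psi(\xi)=1$ for $|\xi|\le1$ and $\psi(\xi)=0$ for $|\xi|\ge2$. Let $S_j$, $j\in\Z$, be the Fourier multiplier with symbol $\psi(2^{-j}\xi)$, and for $j\ge0$ put
\[
\Delta_j=S_j-S_{j-1},\qquad \tilde\Delta_j=S_{j+1}-S_{j-2}.
\]
Then $\tilde\Delta_j\Delta_j=\Delta_j$, and the symbol of $\tilde\Delta_j$ vanishes for $|\xi|\le2^{j-2}$. Moreover, $\tilde\Delta_j$ is convolution with $K_j=4^jK(2^j\cdot)$ for an even Schwartz function $K$.

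For $r\in\R$ let $\cC^r$ be the completion of the real mean-zero trigonometric polynomials under $\|f\|_r=\sup_{j\ge0}2^{jr}\|\Delta_jf\|_{L^\infty}$. This is a separable Banach space on which $S_n$ converges strongly to the identity and $e^{-t\Lambda^\alpha}$ is strongly continuous. We use the standard Bernstein and smoothing estimates (cf., e.g., \cite[Chapter~2]{BCD})
\begin{equation}\label{eq:standard}
\|\Delta_jf\|_{L^\infty}+\|\tilde\Delta_jf\|_{L^\infty}\le C2^{2j/p}\|f\|_{L^p},
\qquad
\|e^{-t\Lambda^\alpha}f\|_{r+\kappa}\le Ct^{-\kappa/\alpha}\|f\|_r\quad(\kappa\ge0).
\end{equation}

\section{A priori bounds}\label{sec:apriori}

The aim of this section is Proposition~\ref{prop:apriori}. We first fix the setting and prove the deterministic estimates on which it rests.

\subsection{Setting}\label{sec:setting}

Let $\alpha\in(1,2]$, $M\in(0,\infty)$, and $0\le s_0<s<\min\{\alpha-1,1/2\}$. Let $m\in C^\infty(\R^2;\R^2)$ be odd and satisfy
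\[
\xi\cdot m(\xi)=0,\qquad |\partial^nm(\xi)|\le C_n(1+|\xi|)^{-|n|}\quad\text{for all multi-indices }n.
\]
Let $\cR$ be the Fourier multiplier with symbol $\mathrm{i}\,m$, and for smooth $f,g$ put
\[
B(f,g)=\cR f\cdot\nabla g=\dv(g\,\cR f),\qquad F(f,g)=\tfrac12\bigl(B(f,g)+B(g,f)\bigr).
\]
The operator $\cR$ annihilates constants and is bounded on $L^2(\R^2)$ and on $L^q(\T^2)$, $1<q<\infty$. Away from the origin its kernel is smooth and rapidly decreasing, with gradient bounded by $C|y|^{-3}$ (cf., e.g., Stein~\cite[Chapter~VI]{Stein}).

Let $W^k$, $k\in\Z^2\setminus\{0\}$, be independent standard Brownian motions with respect to a normal filtration. Let $\sigma_k\in\R$ satisfy $|\sigma_k|\le M|k|^{s_0-1+\alpha/2}$, and put
\[
W_t=\sum_k\sigma_kW^k_te_k,\qquad O_t=\int_0^te^{-(t-r)\Lambda^\alpha}dW_r.
\]
Then
\begin{equation}\label{eq:trace}
\sum_k\sigma_k^2\,\|\Delta_je_k\|_{L^\infty}^2\le C2^{j(2s_0+\alpha)},
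\end{equation}
and hence $\E|\Delta_j(O_t-O_{t'})(x)|^2\le C4^{js_0}\min\{1,2^{j\alpha}|t-t'|\}$. By Gaussianity, \eqref{eq:standard}, and Kolmogorov's criterion, $O$ has a version with continuous paths in $\cC^{-s}$, which we fix. By Fernique's theorem, $\sup_{t\le1}\|O_t\|_{-s}$ has moments of all orders.

Put $\eps=\frac18\min\{s-s_0,\ \alpha-1-s,\ \frac12-s\}$. Let $\beta=\alpha$ if $\alpha<2$ and $\beta=2-\eps$ if $\alpha=2$. Thus $\beta\in(1,2)$ and
\begin{equation}\label{eq:exponents}
s_0+8\eps\le s,\qquad s+8\eps\le\tfrac12,\qquad 1+s+7\eps\le\alpha-\eps\le\beta.
\end{equation}
For $f\in C^1(\T^2)$ and even integers $q\ge2$ put
\[
\Gamma(f)(x)=\int\frac{|\delta_yf(x)|^2}{|y|^{2+\beta}}\,dy,
\qquad
\cD_q(f)=\int_{\T^2}f^{q-2}\,\Gamma(f)\,dx.
\]
Constants $C,c>0$ may change from line to line. They may depend on $\alpha,s_0,s,M,m$ and on the exponents in the statement at hand. They do not depend on frequency indices, on time, or on the initial datum.

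\subsection{Coercivity and a shift of the mass}

The first lemma is a quantitative form of the positivity of fractional dissipation in $L^q$ (cf., e.g., \cite{CC}).

\begin{lemma}\label{lem:diss}
Work in the setting of Subsection~\ref{sec:setting}, let $q\ge2$ be even, and let $f$ be smooth with mean zero. Then
\begin{enumerate}[(i)]
\item $\int_{\T^2}f^{q-1}\Lambda^\alpha f\,dx\ge c\,\cD_q(f)$ and
\item $\|f\|_{L^q}^q\le\|f\|_{L^{2q}}^q\le C\,\cD_q(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
For $a,b\in\R$ and $n\ge0$ we have
\begin{equation}\label{eq:elementary}
\tfrac12(|a|^n+|b|^n)|a-b|\le\bigl|a|a|^n-b|b|^n\bigr|\le(n+1)(|a|^n+|b|^n)|a-b|.
\end{equation}
The upper bound is the mean value theorem. The lower bound follows from
\[
(a-b)(a|a|^n-b|b|^n)=\tfrac12(|a|^n+|b|^n)(a-b)^2+\tfrac12(|a|^n-|b|^n)(a^2-b^2).
\]
Put $g=f|f|^{q/2-1}$. Inequality \eqref{eq:elementary} and the substitution $(x,y)\mapsto(x+y,-y)$ show that $\cD_q(f)$ is comparable to $\int\Gamma(g)\,dx$. By Plancherel's identity the latter is a constant multiple of $\sum_k|k|^\beta|\hat g(k)|^2$.

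If $\alpha<2$, then
\[
\int f^{q-1}\Lambda^\alpha f\,dx=c\iint\frac{\delta_y(f^{q-1})\,\delta_yf}{|y|^{2+\alpha}}\,dx\,dy,
\]
and (i) follows from \eqref{eq:elementary} with $n=q-2$. If $\alpha=2$, then the left side equals $4(q-1)q^{-2}\|\nabla g\|_{L^2}^2$, and (i) follows from $|k|^2\ge|k|^\beta$.

For (ii), restrict the integral defining $\Gamma(f)$ to $[-\pi,\pi]^2$. Since $f$ has mean zero, Jensen's inequality gives $\Gamma(f)\ge cf^2$, so that $\|g\|_{L^2}^2\le C\cD_q(f)$. Hence $\|g\|_{H^{\beta/2}}^2\le C\cD_q(f)$. The embedding $H^{\beta/2}\subset L^4$ and the identity $\|g\|_{L^4}^2=\|f\|_{L^{2q}}^q$ give (ii).
\end{proof}

The next lemma modifies $\Lambda^\alpha$ only at frequencies which $\tilde\Delta_j$ removes, and yet produces a mass of order $2^{j\beta}$ on all functions. For functions localised in frequency, a lower bound of this kind is the Bernstein inequality of Chen, Miao, \& Zhang~\cite{CMZ}. We need it without localisation.

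Fix an even Schwartz function $\rho\ge0$ with integral one whose Fourier transform is supported in $\{|\xi|\le1/4\}$, and put $\rho_j=4^j\rho(2^j\cdot)$.

\begin{lemma}[Shift of the mass]\label{lem:mass}
Work in the setting of Subsection~\ref{sec:setting} and let $p\ge2$ be even. Then there is $c_p>0$ such that, with
\[
\eta_j=c_p2^{j\beta},\qquad A_jf=\Lambda^\alpha f+\eta_j\,\rho_j*f,
\]
we have for all $j\ge0$ and all smooth mean-zero $f$ that
\begin{enumerate}[(i)]
\item $\tilde\Delta_jA_jf=\Lambda^\alpha\tilde\Delta_jf$ and
\item $\int_{\T^2}f^{p-1}A_jf\,dx\ge\eta_j\|f\|_{L^p}^p$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Item (i) follows from the Fourier supports. Since $\rho_j$ is even and $\rho_j(y)\le C2^{-j\beta}|y|^{-2-\beta}$, inequality \eqref{eq:elementary} and Lemma~\ref{lem:diss}(i) give
\begin{align*}
\int f^{p-1}(f-\rho_j*f)\,dx&=\frac12\iint\rho_j(y)\,\delta_y(f^{p-1})\,\delta_yf\,dx\,dy\\
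&\le C2^{-j\beta}\cD_p(f)\le C'2^{-j\beta}\int f^{p-1}\Lambda^\alpha f\,dx.
\end{align*}
This is (ii) with $c_p=1/C'$.
\end{proof}

\subsection{Properties of the nonlinearity}

The oddness of $m$ produces a cancellation between high frequencies. It goes back to Resnick~\cite{Resnick} and Marchand~\cite{Marchand} and is also used in~\cite{HLZZ}. We need the following version.

\begin{lemma}\label{lem:bilinear}
Work in the setting of Subsection~\ref{sec:setting} and let $r_1,r_2>0$ satisfy $r_1+r_2<1$. Then $F$ extends uniquely to a bounded bilinear map $\cC^{-r_1}\times\cC^{-r_2}\to\cC^{-1-r_1-r_2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:bilinear}]
Let $f,g$ be mean-zero trigonometric polynomials with $\|f\|_{-r_1}\le1$ and $\|g\|_{-r_2}\le1$. Put $f_n=\Delta_nf$, $g_l=\Delta_lg$, and $Q_{nl}=g_l\,\cR f_n+f_n\,\cR g_l$, so that $2F(f,g)=\sum_{n,l}\dv Q_{nl}$. On frequencies $2^{n-3}\le|\xi|\le2^{n+3}$ the operator $\cR$ is convolution with an odd kernel $G_n$, and the bounds on $m$ give
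\[
\int(1+2^n|y|)\,|G_n(y)|\,dy\le C.
\]
In particular $\|Q_{nl}\|_{L^\infty}\le C2^{r_1n+r_2l}$. The terms with $n,l\le j+2$ therefore contribute at most $C2^{j(1+r_1+r_2)}$ to $\|\Delta_jF(f,g)\|_{L^\infty}$.

If $\max\{n,l\}\ge j+3$, then $\Delta_jQ_{nl}=0$ unless $|n-l|\le2$. In that case put $h_y(x)=f_n(x-y)g_l(x)$. Since $G_n$ is odd,
\[
Q_{nl}(x)=\int G_n(y)\,\bigl(h_y(x)-h_y(x+y)\bigr)\,dy.
\]
Moreover, $\|\nabla\Delta_j(h_y-h_y(\cdot+y))\|_{L^\infty}\le C4^j|y|\,\|h_y\|_{L^\infty}$. Hence these terms contribute at most
\[
C\sum_{n>j}4^j2^{-n}2^{(r_1+r_2)n}\le C2^{j(1+r_1+r_2)}.
\]
The assertion follows by density.
\end{proof}

Next we bound the increments of $\cR w$ at a point by $\Gamma(w)$ at the same point. Because the estimate is pointwise, it may be multiplied by the weight $w^{q-2}$, about which nothing is known. The argument is that of Calder\'on \& Zygmund~\cite{CZ} for pointwise smoothness classes. Pointwise control of the SQG velocity by the dissipation also underlies Constantin \& Vicol~\cite{CV}.

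\begin{lemma}\label{lem:pointwise}
Work in the setting of Subsection~\ref{sec:setting}, let $w\in C^\infty(\T^2)$, and put $u=\cR w$. Then we have for all $x\in\T^2$ and $j\ge0$ that
\[
\int|\nabla K_j(y)|\,\bigl(|\delta_yw(x)|^2+|\delta_yu(x)|^2\bigr)\,dy\le C2^{j(1-\beta)}\,\Gamma(w)(x).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pointwise}]
We may take $x=0$. Put $f=w-w(0)$ and $G=\Gamma(w)(0)^{1/2}$. Let $[g]_r$ be the root mean square of $g$ over the disc $D_r=\{|y|\le r\}\subset\R^2$. The definition of $\Gamma$ gives
\begin{equation}\label{eq:discw}
[f]_r\le CGr^{\beta/2}\qquad\text{for all }r>0.
\end{equation}
Fix $r$ and write $u=u_1+u_2$, where $u_1=\cR(f\mathbf 1_{D_{2r}})$ and $u_2=\cR(f\mathbf 1_{\R^2\setminus D_{2r}})$. Boundedness on $L^2(\R^2)$ gives $[u_1]_r\le C[f]_{2r}\le CGr^{\beta/2}$. On $D_r$ the kernel bound, \eqref{eq:discw}, and $\beta<2$ give
\[
|\nabla u_2|\le C\int_{|y|>2r}\frac{|f(y)|}{|y|^3}\,dy
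\le C\sum_{n\ge1}(2^nr)^{-1}[f]_{2^{n+1}r}\le CGr^{\beta/2-1}.
\]
Hence the vector $v_r=u_2(0)$ satisfies $[u-v_r]_r\le CGr^{\beta/2}$. Comparing the radii $r$ and $r/2$ yields $|v_r-v_{r/2}|\le CGr^{\beta/2}$. Since $u$ is continuous, $v_r\to u(0)$ as $r\to0$. Summing over dyadic radii, we obtain
\begin{equation}\label{eq:discu}
[u-u(0)]_r\le CGr^{\beta/2}\qquad\text{for all }r>0.
\end{equation}
Finally, $|\nabla K_j(y)|\le C2^{3j}(1+2^j|y|)^{-5}$. By \eqref{eq:discw} and \eqref{eq:discu} the integral in the statement is at most
\[
C\sum_{n\ge0}2^{3j-5n}\,2^{(n-j)(2+\beta)}G^2\le C2^{j(1-\beta)}G^2.\qedhere
\]
\end{proof}

For smooth $w$ and $Y$ define the commutator
\[
\mathcal K_j(w,Y)=\tilde\Delta_jB(w,Y)-B(w,\tilde\Delta_jY).
\]
We express it through increments, in the manner of Constantin, E, \& Titi~\cite{CET}.

\begin{prop}[Absorption of the commutator]\label{prop:comm}
Work in the setting of Subsection~\ref{sec:setting}, let $p,q\ge2$ be even, and let $w,Y$ be smooth with mean zero. Then we have for all $j\ge0$ that
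\[
\Bigl|\int_{\T^2}w^{q-1}\,\mathcal K_j(w,Y)\,dx\Bigr|\le C2^{j(1-\beta+4/p)}\,\|Y\|_{L^p}\,\cD_q(w).
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:comm}]
Put $u=\cR w$ and $g=w^{q-1}$. Then
\[
\mathcal K_j(w,Y)(x)=\int\nabla K_j(y)\cdot\bigl(u(x-y)-u(x)\bigr)\,Y(x-y)\,dy.
\]
We multiply by $g(x)$, integrate, and replace $x$ by $x+y$. Since $\dv u=0$, we have $\int\nabla K_j(y)\cdot\delta_yu(x)\,dy=0$, so $g(x+y)$ may be replaced by $\delta_yg(x)$. This gives
\[
\int g\,\mathcal K_j(w,Y)\,dx=-\int_{\T^2}Y(x)\int\nabla K_j(y)\cdot\delta_yu(x)\;\delta_yg(x)\,dy\,dx.
\]
It therefore suffices to bound $H(x)=\int|\nabla K_j(y)|\,|\delta_yu(x)|\,|\delta_yg(x)|\,dy$ in $L^{p/(p-1)}$.

By \eqref{eq:elementary} we have $|\delta_yg(x)|\le C(w(x)^{q-2}+w(x+y)^{q-2})|\delta_yw(x)|$. The substitution $(x,y)\mapsto(x+y,-y)$ shows that the two summands contribute equally to the resulting bound for $\|H\|_{L^1}$. The Cauchy--Schwarz inequality in $y$ and Lemma~\ref{lem:pointwise} thus give
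\[
\|H\|_{L^1}\le C\int_{\T^2}w^{q-2}\int|\nabla K_j(y)|\,|\delta_yu|\,|\delta_yw|\,dy\,dx\le C2^{j(1-\beta)}\cD_q(w).
\]
The inequalities of Minkowski and H\"older and Lemma~\ref{lem:diss}(ii) give
\[
\|H\|_{L^2}\le C2^j\|u\|_{L^{2q}}\|w\|_{L^{2q}}^{q-1}\le C2^j\cD_q(w).
\]
Hence $\|H\|_{L^{p/(p-1)}}\le\|H\|_{L^1}^{1-2/p}\|H\|_{L^2}^{2/p}\le C2^{j(1-\beta+2\beta/p)}\cD_q(w)$. Since $\beta<2$, the claim follows.
\end{proof}

\subsection{Transported Ornstein--Uhlenbeck processes}\label{sec:system}

Fix an even integer $q>4/s$, let $p$ be the smallest even integer with $p\ge3q/\eps$, and let $\eta_j$ and $A_j$ be as in Lemma~\ref{lem:mass}. Put
\[
a_j=2^{j(s-2\eps)},\qquad L_j=2^{j(s+\eps)}.
\]
The number $a_j$ will bound the typical size of the $j$-th process, and $L_j$ is a truncation level. Fix a Lipschitz function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

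Let $1\le J\le N$ be integers. All sums over $j$ in the rest of this section run from $J$ to $N$. Let $w_\circ\in L^q$ have mean zero and let $z_\circ\in\cC^{-s}$ satisfy $\|z_\circ\|_{-s}\le1$. We consider the system
\begin{align}
dY^j&=-\bigl[A_jY^j+B(w,Y^j)+\Delta_jB(Z,Z)\bigr]dt+\chi_j\,\Delta_j\,dW,\qquad J\le j\le N,\label{eq:Y}\\
dw&=-\Bigl[\Lambda^\alpha w+B(w+Z,w)-\sum_j\mathcal K_j(w,Y^j)+S_{J-1}B(Z,Z)\Bigr]dt\notag\\
&\qquad+\Bigl[S_{J-1}+\sum_j(1-\chi_j)\Delta_j\Bigr]dW,\label{eq:w}
\end{align}
where
\[
Z=\sum_j\tilde\Delta_jY^j,\qquad\chi_j=\chi\bigl(\|Y^j\|_{L^p}/L_j\bigr),\qquad
Y^j_0=\Delta_jz_\circ,\qquad w_0=S_Nw_\circ+S_{J-1}z_\circ.
\]
When $Y^j$ is unusually large, the factor $\chi_j$ diverts its noise to $w$.

\begin{lemma}\label{lem:system}
In the situation just described,
\begin{enumerate}[(i)]
\item the system \eqref{eq:Y}--\eqref{eq:w} has a unique maximal adapted solution with mean-zero components in $\mathbb X=L^q\times(L^p)^{N-J+1}$, and its norm is unbounded if its lifetime is finite,
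\item before the lifetime all components have continuous paths in $C^n(\T^2)$ for every $n\in\N$, and
\item the process $\theta^N=w+Z$ starts from $S_N(w_\circ+z_\circ)$ and satisfies
\begin{equation}\label{eq:thetaN}
d\theta^N=-\bigl[\Lambda^\alpha\theta^N+F(\theta^N,\theta^N)-(1-S_N)F(Z,Z)\bigr]dt+S_N\,dW.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:system}]
Write the system in mild form with the semigroup $e^{-t\Lambda^\alpha}$. For $r\in\{p,q\}$ and $t\in(0,1]$, the inequalities of Young and H\"older give
\[
\|e^{-t\Lambda^\alpha}\dv(vf)\|_{L^r}\le Ct^{-(1+2/q)/\alpha}\|v\|_{L^q}\|f\|_{L^r}.
\]
The singularity is integrable because $2/q<\alpha-1$. This controls the transport terms. The remaining drift terms are continuous polynomials on $\mathbb X$ with finite-dimensional range. The noise coefficients are bounded and Lipschitz, involve finitely many Brownian motions, and take values in a fixed finite-dimensional space of trigonometric polynomials. If the drift is cut off outside a ball, the mild equation is therefore a contraction on the adapted processes in $L^2(\Omega;C([0,T];\mathbb X))$ for small $T$. Iterating in time and enlarging the ball proves (i).

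The initial values and the stochastic convolutions are trigonometric polynomials. The products in the transport terms lie in $L^{q/2}$, so the drift is continuous with values in $\cC^{-1-4/q}$. Since $4/q<\alpha-1$, estimate \eqref{eq:standard} shows that all components are continuous with values in $\cC^\kappa$ for some $\kappa>0$. For $\kappa>0$ the map $B$ is bounded from $\cC^\kappa\times\cC^\kappa$ to $\cC^{\kappa-1}$. Each further use of \eqref{eq:standard} thus gains $(\alpha-1)/2$ derivatives, which proves (ii).

Apply $\tilde\Delta_j$ to \eqref{eq:Y} and sum over $j$. By Lemma~\ref{lem:mass}(i),
\[
dZ=-\Bigl[\Lambda^\alpha Z+B(w,Z)+\sum_j\mathcal K_j(w,Y^j)+(S_N-S_{J-1})B(Z,Z)\Bigr]dt+\sum_j\chi_j\Delta_j\,dW.
\]
Adding \eqref{eq:w} proves (iii).
\end{proof}

\subsection{A priori bounds in subcritical norms}

\begin{prop}[A priori bounds]\label{prop:apriori}
Work in the setting of Subsections~\ref{sec:setting} and~\ref{sec:system}. Then there are $J\in\N$ and $C,c>0$, depending only on $\alpha,s_0,s,M,m,q$, such that for all $N\ge J$ and all admissible $w_\circ,z_\circ$ the solution of \eqref{eq:Y}--\eqref{eq:w} is global and
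\begin{enumerate}[(i)]
\item almost surely $\sup_{t\ge0}\|Z_t\|_{-s-2\eps}\le C$,
\item $\sup_{t\ge1}\E\|Z_t\|_{-s+\eps}^p\le C$,
\item for all $t\ge0$ we have $\E\|w_t\|_{L^q}^q\le C(1+e^{-ct}\|w_\circ\|_{L^q}^q)$, and
\item for all $T,R>0$ we have $\P(\sup_{t\le T}\|w_t\|_{L^q}\ge R)\le CR^{-q}(1+T+\|w_\circ\|_{L^q}^q)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
The constants $C_0,C_1,C_2$ below do not depend on $J$ or $N$.

\emph{Step 1: a deterministic bound for $Y^j$.}
Let $\tau$ be the minimum of the lifetime and the first time at which $\|Y^j\|_{L^p}\ge3L_j$ for some $j$. Note that $\|Y^j_0\|_{L^p}\le2^{js}\le L_j$. Before $\tau$, estimate \eqref{eq:standard} and $2/p\le\eps$ give
\begin{equation}\label{eq:Zbound}
\|Z\|_{-s-2\eps}\le C_0.
\end{equation}
Lemma~\ref{lem:bilinear} and \eqref{eq:exponents} then give
\[
\|\Delta_jB(Z,Z)\|_{L^\infty}\le C2^{j(1+2s+4\eps)}\le C_1\eta_ja_j.
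\]
By \eqref{eq:exponents}, the right side of \eqref{eq:trace} is at most $C\eta_ja_j^2$.

Put $U_j=\|Y^j\|_{L^p}^p$. By Lemma~\ref{lem:system}(ii) we may apply It\^o's formula at each point of $\T^2$ and integrate. The transport term vanishes because $\dv\cR w=0$. With Lemma~\ref{lem:mass}(ii) we obtain, before $\tau$,
\begin{equation}\label{eq:itoY}
dU_j\le\eta_j\bigl[-pU_j+pC_1a_jU_j^{1-1/p}+C\chi_j^2a_j^2U_j^{1-2/p}\bigr]dt
+p\chi_j\bigl\langle(Y^j)^{p-1},\Delta_j\,dW\bigr\rangle.
\end{equation}
We require that $C_12^{-3J\eps}\le1$, so that $C_1a_j\le L_j$ for $j\ge J$.

Consider a time interval before $\tau$ on which $\|Y^j\|_{L^p}\ge2L_j$. There $\chi_j=0$ and the drift in \eqref{eq:itoY} is negative. The martingale term is constant there, since almost surely a continuous local martingale is constant on every interval on which its quadratic variation is constant. Thus $U_j$ does not increase on such an interval. It follows that
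\begin{equation}\label{eq:Ybound}
\|Y^j\|_{L^p}\le2L_j
\end{equation}
before $\tau$. By continuity $\tau$ equals the lifetime, and \eqref{eq:Zbound}--\eqref{eq:Ybound} hold up to the lifetime.

\emph{Step 2: the $L^q$-estimate for $w$.}
Proposition~\ref{prop:comm}, \eqref{eq:Ybound}, $4/p\le\eps$, and \eqref{eq:exponents} give
\[
\sum_j\Bigl|\int w^{q-1}\mathcal K_j(w,Y^j)\,dx\Bigr|
\le C\sum_j2^{j(1-\beta+s+2\eps)}\cD_q(w)\le C_22^{-J\eps}\cD_q(w).
\]
We now fix $J$ so large that the requirement of Step~1 holds and $C_22^{-J\eps}$ is at most half of the constant in Lemma~\ref{lem:diss}(i). From here on constants may depend on this $J$. In particular,
\[
\|S_{J-1}B(Z,Z)\|_{L^\infty}\le C,\qquad\|w_0\|_{L^q}\le C(1+\|w_\circ\|_{L^q}).
\]
Put $\Sigma=1+\sum_j4^j\mathbf 1_{\{\chi_j\ne1\}}$. By \eqref{eq:trace}, the triangle inequality in $\ell^2$, and $s_0+\alpha/2\le2$, the quadratic variation of $w(x)$ grows at a rate of at most $C\Sigma^2$ for every $x$. The term $B(w+Z,w)$ vanishes when tested against $w^{q-1}$. It\^o's formula, Lemma~\ref{lem:diss}, and Young's inequality therefore give, with a local martingale $\mathcal M$,
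\begin{equation}\label{eq:itow}
\begin{split}
d\|w\|_{L^q}^q&\le\bigl[-c\,\cD_q(w)+C\|w\|_{L^q}^{q-1}+C\Sigma^2\|w\|_{L^q}^{q-2}\bigr]dt+d\mathcal M\\
&\le\bigl[-c\|w\|_{L^q}^q+C\Sigma^q\bigr]dt+d\mathcal M.
\end{split}
\end{equation}
Let $\tau_R$ be the first time at which $\|w\|_{L^q}\ge R$. By \eqref{eq:Ybound} and Lemma~\ref{lem:system}(i), the lifetime equals $\sup_R\tau_R$. Optional stopping in \eqref{eq:itow} gives
\begin{equation}\label{eq:stopped}
R^q\,\P(\tau_R\le T)\le\|w_0\|_{L^q}^q+C\,\E\int_0^{T\wedge\tau_R}\Sigma_t^q\,dt.
\end{equation}
For fixed $N$ the process $\Sigma$ is bounded. Hence the solution is global, and \eqref{eq:Zbound} proves (i).

\emph{Step 3: moments of $Y^j$.}
By Young's inequality the drift in \eqref{eq:itoY} is at most $\eta_j(-U_j+Ca_j^p)$. By \eqref{eq:Ybound} the stochastic integral is a martingale. Consequently,
\begin{equation}\label{eq:momentY}
\E\|Y^j_t\|_{L^p}^p\le e^{-\eta_jt}2^{jps}+Ca_j^p.
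\end{equation}
For $t\ge1$ the right side is at most $Ca_j^p$. With \eqref{eq:standard} and $p\eps\ge3$ this gives
\[
\E\|Z_t\|_{-s+\eps}^p\le C\sum_j2^{-jp(s-\eps)}4^ja_j^p=C\sum_j2^{j(2-p\eps)}\le C,
\]
which is (ii).

\emph{Step 4: bounds which are uniform in $N$.}
For every $t\ge0$, estimate \eqref{eq:momentY} and Markov's inequality give
\[
\P(\chi_j(t)\ne1)\le\P(\|Y^j_t\|_{L^p}>L_j)\le C2^{-jp\eps}.
\]
Since $p\eps\ge3q$, it follows that
\[
(\E\Sigma_t^q)^{1/q}\le1+C\sum_j4^j2^{-jp\eps/q}\le C.
\]
Inserting this into \eqref{eq:stopped} proves (iv). For (iii), multiply \eqref{eq:itow} by $e^{ct}$, stop at $\tau_R$, take expectations, and let $R\to\infty$ using Fatou's lemma.
\end{proof}

\section{Main result}\label{sec:main}

We now pass to the limit $N\to\infty$ in \eqref{eq:thetaN}. As in~\cite{JSW}, convergence is proved path by path and is then combined with the moment bounds.

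\subsection{Pathwise convergence}

For $T>0$ let $\cX_T=C([0,T];\cC^{-s})$, and write $(\cI f)_t=\int_0^te^{-(t-r)\Lambda^\alpha}f_r\,dr$. Let $\cU_T$ be the set of those $h\in\cX_T$ for which the equation
\begin{equation}\label{eq:fixed}
\theta=h-\cI F(\theta,\theta)
\end{equation}
has a solution $\theta\in\cX_T$.

\begin{lemma}\label{lem:pathwise}
Work in the setting of Subsection~\ref{sec:setting} and let $T>0$. Then
\begin{enumerate}[(i)]
\item for $h\in\cU_T$ the solution of \eqref{eq:fixed}, denoted by $\Phi_T(h)$, is unique,
\item the set $\cU_T$ is open and $\Phi_T\colon\cU_T\to\cX_T$ is continuous, and
\item if $h_n\in\cU_T$ converge to $h$ in $\cX_T$ and $\liminf_n\|\Phi_T(h_n)\|_{\cX_T}<\infty$, then $h\in\cU_T$ and $\Phi_T(h_n)\to\Phi_T(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pathwise}]
Lemma~\ref{lem:bilinear} and \eqref{eq:standard} give
\begin{equation}\label{eq:duhamel}
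\|(\cI F(f,g))_t\|_{-s}\le C\int_0^t(t-r)^{-(1+s)/\alpha}\|f_r\|_{-s}\|g_r\|_{-s}\,dr,
\end{equation}
where $(1+s)/\alpha<1$. Suppose that $\theta,\theta'$ solve \eqref{eq:fixed} with data $h,h'$ on $[0,T']\subset[0,T]$ and are bounded there by $R$. Gronwall's inequality for weakly singular kernels (cf., e.g., Henry~\cite[Lemma~7.1.1]{Henry}) yields
\begin{equation}\label{eq:lipschitz}
\|\theta-\theta'\|_{\cX_{T'}}\le C(R,T)\|h-h'\|_{\cX_{T'}}.
\end{equation}
This proves (i).

By \eqref{eq:duhamel} and the contraction principle, \eqref{eq:fixed} is solvable on an interval whose length depends only on $\|h\|_{\cX_T}$. It can be restarted at a time $t_1$ with the datum $h_{t_1+t}+e^{-t\Lambda^\alpha}(\theta_{t_1}-h_{t_1})$. Thus a solution continues as long as it stays bounded. If $h\in\cU_T$ and $h'$ is close enough to $h$, then \eqref{eq:lipschitz} prevents the maximal solution for $h'$ from reaching distance one from $\Phi_T(h)$. This and \eqref{eq:lipschitz} prove (ii).

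In (iii), a bounded subsequence of $\Phi_T(h_n)$ is a Cauchy sequence by \eqref{eq:lipschitz}, and its limit solves \eqref{eq:fixed}. The whole sequence converges by (ii).
\end{proof}

\subsection{A Lyapunov-type function}

For even $q>4/s$ and $f\in\cC^{-s}$ put
\[
V_q(f)=\inf\bigl\{\|w\|_{L^q}\colon w\in L^q\text{ has mean zero and }\|f-w\|_{-s}\le1\bigr\}.
\]

\begin{lemma}\label{lem:V}
Work in the setting of Subsection~\ref{sec:setting} and let $q>4/s$ be even. Then
\begin{enumerate}[(i)]
\item the function $V_q$ is locally bounded and lower semicontinuous on $\cC^{-s}$,
\item for $f\in\cC^{-s}$ we have $\|f\|_{-s}\le1+CV_q(f)$, and
\item for mean-zero $w\in L^q$ and $z\in\cC^{-s+\eps}$ we have $V_q(w+z)\le\|w\|_{L^q}+C(1+\|z\|_{-s+\eps})^{s/\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:V}]
If $w$ is a trigonometric polynomial with $\|f-w\|_{-s}\le1/2$, then $V_q\le\|w\|_{L^q}$ on the ball of radius $1/2$ around $f$. Next let $f_n\to f$ and let $V_q(f_n)$ converge to $v$. Almost optimal functions $w_n$ have a weak limit point $w$ in $L^q$ with $\|w\|_{L^q}\le v$. Since each $\Delta_j$ has finite rank, $\|f-w\|_{-s}\le1$. This proves (i). Item (ii) follows from \eqref{eq:standard}.

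For (iii), note that
\[
\|z-S_nz\|_{-s}\le C2^{-n\eps}\|z\|_{-s+\eps},\qquad\|S_nz\|_{L^\infty}\le C2^{n(s-\eps)}\|z\|_{-s+\eps}.
\]
Take the smallest $n\ge0$ for which the first bound is at most one, and use $w+S_nz$ in the definition of $V_q$.
\end{proof}

\subsection{Global solutions and strong convergence}

\begin{theorem}\label{thm:main}
Work in the setting of Subsection~\ref{sec:setting} and let $\phi\in\cC^{-s}$. Then
\begin{enumerate}[(i)]
\item there is an adapted process $\theta=\theta^\phi$ with paths in $C([0,\infty);\cC^{-s})$, unique up to indistinguishability, such that almost surely
\begin{equation}\label{eq:mild}
\theta_t=e^{-t\Lambda^\alpha}\phi-(\cI F(\theta,\theta))_t+O_t\qquad\text{for all }t\ge0,
\end{equation}
\item for all $r\in(0,\infty)$ we have $\sup_{t\ge0}\E\|\theta_t\|_{-s}^r<\infty$, and for every even $q>4/s$ there are $C,c>0$, depending only on $\alpha,s_0,s,M,m,q$, such that
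\begin{equation}\label{eq:lyapunov}
\E\,V_q(\theta_t)^q\le C\bigl(1+e^{-ct}V_q(\phi)^q\bigr)\qquad\text{for all }t\ge1,
\end{equation}
and
\item the solutions $\theta^{(n)}$ with datum $S_n\phi$ and noise $S_nW$ satisfy for all $T,r\in(0,\infty)$ that $\theta^{(n)}\to\theta$ almost surely in $\cX_T$ and
\[
\lim_{n\to\infty}\sup_{t\le T}\E\|\theta_t-\theta^{(n)}_t\|_{-s}^r=0.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an even $q>4/s$ and write $\phi=w_\circ+z_\circ$ with $\|z_\circ\|_{-s}\le1$ and $\|w_\circ\|_{L^q}\le V_q(\phi)+1$. Let $J$ be given by Proposition~\ref{prop:apriori}. For $N\ge J$ let $\theta^N=w^N+Z^N$ be the process of Lemma~\ref{lem:system}(iii).

Fix $T>0$ and put $h_t=e^{-t\Lambda^\alpha}\phi+O_t$. By \eqref{eq:thetaN} we have $\theta^N=\Phi_T(h^N)$, where
\[
h^N=S_Nh+\cI(1-S_N)F(Z^N,Z^N).
\]
Proposition~\ref{prop:apriori}(i) and Lemma~\ref{lem:bilinear} give $\|(1-S_N)F(Z^N,Z^N)\|_{-1-2s-5\eps}\le C2^{-N\eps}$. Since $1+s+5\eps<\alpha$, estimate \eqref{eq:standard} shows that $h^N\to h$ in $\cX_T$ almost surely. Lemma~\ref{lem:bilinear}, \eqref{eq:standard}, and Proposition~\ref{prop:apriori}(i) also give
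\begin{equation}\label{eq:upgrade}
\begin{split}
\|\theta^N_t\|_{-s}&\le\|h^N_t\|_{-s}+C\int_0^t(t-r)^{-(1+s+4\eps)/\alpha}\|\theta^N_r\|_{-s-2\eps}^2\,dr\\
&\le\|h^N_t\|_{-s}+C\int_0^t(t-r)^{-(1+s+4\eps)/\alpha}\bigl(1+\|w^N_r\|_{L^q}^2\bigr)\,dr.
\end{split}
\end{equation}
By Fatou's lemma and Proposition~\ref{prop:apriori}(iv),
\[
\P\Bigl(\liminf_{N\to\infty}\sup_{t\le T}\|w^N_t\|_{L^q}>R\Bigr)\le CR^{-q}\bigl(1+T+\|w_\circ\|_{L^q}^q\bigr).
\]
Letting $R\to\infty$ and using \eqref{eq:upgrade}, we find that $\liminf_N\|\theta^N\|_{\cX_T}<\infty$ almost surely. Lemma~\ref{lem:pathwise} now shows that almost surely $h\in\cU_T$ and $\theta^N\to\theta:=\Phi_T(h)$. The limit is adapted. As $T$ was arbitrary and solutions are unique, this proves (i).

Since $qs/\eps\le p$, Lemma~\ref{lem:V}(iii) and Proposition~\ref{prop:apriori}(ii)--(iii) give \eqref{eq:lyapunov} for $\theta^N$, uniformly in $N$. Lower semicontinuity and Fatou's lemma give it for $\theta$. By Lemma~\ref{lem:V}(ii), this bounds the $q$-th moment of $\|\theta_t\|_{-s}$ for $t\ge1$. For $t\le1$ we have $\|h^N_t\|_{-s}\le C(1+\|\phi\|_{-s}+\|O_t\|_{-s})$. Hence \eqref{eq:upgrade}, Minkowski's inequality, Proposition~\ref{prop:apriori}(iii), and Fatou's lemma give
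\begin{equation}\label{eq:short}
\sup_{t\le1}\E\|\theta_t\|_{-s}^{q/2}\le C\Bigl(1+V_q(\phi)^q+\E\sup_{t\le1}\|O_t\|_{-s}^{q/2}\Bigr).
\end{equation}
Since $q$ can be arbitrarily large, (ii) follows.

The noise $S_nW$ satisfies the assumptions of Subsection~\ref{sec:setting} with the same $M$, and $\theta^{(n)}=\Phi_T(S_nh)$. Almost sure convergence thus follows from Lemma~\ref{lem:pathwise}(ii). We have $\sup_nV_q(S_n\phi)<\infty$ by Lemma~\ref{lem:V}(i), and $\|S_nO_t\|_{-s}\le C\|O_t\|_{-s}$. So \eqref{eq:lyapunov} and \eqref{eq:short} bound all moments of $\theta^{(n)}_t$ uniformly in $n$ and $t$. For $\lambda>0$ the Cauchy--Schwarz inequality therefore gives
\[
\sup_{t\le T}\E\|\theta_t-\theta^{(n)}_t\|_{-s}^r\le\lambda^r+C(\phi,r)\,\P\bigl(\|\theta-\theta^{(n)}\|_{\cX_T}>\lambda\bigr)^{1/2}.
\]
Letting $n\to\infty$ and then $\lambda\to0$ proves (iii).
\end{proof}

\section{Long-time behaviour}\label{sec:long}

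In this section $P_t(\phi,\cdot)$ denotes the law of $\theta^\phi_t$ on $\cC^{-s}$.

\subsection{Invariant measures}

\begin{cor}\label{cor:invariant}
Work in the setting of Subsection~\ref{sec:setting}. Then $(P_t)_{t\ge0}$ is a Feller Markov semigroup, and it has an invariant probability measure under which $\|\cdot\|_{-s}$ has moments of all orders.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:invariant}]
If $\phi_n\to\phi$, then $\theta^{\phi_n}_t\to\theta^\phi_t$ almost surely by Lemma~\ref{lem:pathwise}(ii). This gives the Feller property. The process $r\mapsto\theta_{t+r}$ solves \eqref{eq:mild} with $\phi$ replaced by $\theta_t$ and $O_r$ replaced by $O_{t+r}-e^{-r\Lambda^\alpha}O_t$. The latter process has the law of $O$ and is independent of the past up to time $t$. Uniqueness and the measurability of $\Phi_T$ give the Markov property.

Now apply Theorem~\ref{thm:main}(ii) with $\phi=0$ and with $s-\eps$ in place of $s$. It shows that all moments of $\|\theta^0_t\|_{-s+\eps}$ are bounded in time. The embedding $\cC^{-s+\eps}\subset\cC^{-s}$ is compact, so the Krylov--Bogoliubov theorem yields an invariant measure. The moment bounds pass to it by lower semicontinuity.
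\end{proof}

\subsection{Harris' theorem}

We recall Harris' theorem in its discrete-time form; cf., e.g., Hairer, Mattingly, \& Scheutzow~\cite[Theorem~1.5]{HMS} and Hairer~\cite[Theorem~3.6]{HairerNotes}.

\begin{prop}[Harris' theorem]\label{prop:harris}
Let $P$ be a Markov kernel on a Polish space $E$, let $U\colon E\to[0,\infty)$ be measurable with $\sup_E(PU-\frac12U)<\infty$, and assume for every $R>0$ that
\[
\sup\bigl\{\|P(\phi,\cdot)-P(\phi',\cdot)\|_{\mathrm{TV}}\colon U(\phi)\le R,\ U(\phi')\le R\bigr\}<1.
\]
Then $P$ has a unique invariant probability measure $\mu$, and there are $C,c>0$ such that $\|P^n(\phi,\cdot)-\mu\|_{\mathrm{TV}}\le Ce^{-cn}(1+U(\phi))$ for all $\phi\in E$ and $n\in\N$.
\end{prop}

\subsection{Exponential mixing}

We check the second hypothesis of Proposition~\ref{prop:harris} by steering one solution onto another through a shift of the noise. This is a standard device; cf., e.g., Hairer \& Mattingly~\cite{HM} for its use with singular equations.

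\begin{lemma}\label{lem:small}
Work in the setting of Subsection~\ref{sec:setting}, assume that $\inf_k|\sigma_k|>0$, and let $R>0$. Then there is $\delta>0$ such that $\|P_t(\phi,\cdot)-P_t(\phi',\cdot)\|_{\mathrm{TV}}\le1-\delta$ whenever $t\ge1$ and $\|\phi\|_{-s},\|\phi'\|_{-s}\le R$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Write $\theta=\theta^0$. For $t_*\in(0,1]$ put
\[
\tau=t_*\wedge\inf\{t\colon\|\theta_t\|_{-s}\ge1\},\qquad\ell(t)=\min\{1,\,2(1-t/t_*)\}.
\]
For $\|\phi\|_{-s}\le R$ consider on $[0,t_*]$ the equation
\begin{equation}\label{eq:zeta}
\zeta_t=e^{-t\Lambda^\alpha}\phi-\bigl(\cI F(2\theta_{\cdot\wedge\tau}+\ell\zeta,\zeta)\bigr)_t.
\end{equation}
Choose $t_*$, independently of $\phi$, so small that $\P(\tau=t_*)\ge1/2$ and that, by \eqref{eq:duhamel}, the contraction principle solves \eqref{eq:zeta} in a ball of $\cX_{t_*}$ whose radius depends only on $R$. The solution $\zeta$ is adapted.

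We claim that $\zeta$ is bounded in $L^2$ on $[t_*/2,t_*]$, uniformly in $\phi$ and in the sample point. Put $\kappa=(\alpha-1-s)/2$. Suppose that $\zeta$ is uniformly bounded in $\cC^{-r}$ on $[t',t_*]$ for some $r\in(0,s]$. By Lemma~\ref{lem:bilinear}, the nonlinearity in \eqref{eq:zeta} is then uniformly bounded in $\cC^{-1-s-r}$ there. Restart \eqref{eq:zeta} at $t'$. Since $1+s+\kappa<\alpha$, estimate \eqref{eq:standard} gives a uniform bound in $\cC^{-r+\kappa}$ on $[t'',t_*]$ for each $t''>t'$. Starting from $r=s$, finitely many steps reach an exponent $r\in(0,\kappa)$, and one more step proves the claim.

Put $g=\mathbf 1_{[0,\tau]}\ell'\zeta$. Since $\ell'=0$ on $[0,t_*/2)$ and $\inf_k|\sigma_k|>0$, there is a deterministic $M_1$, independent of $\phi$, with
\[
\int_0^{t_*}\sum_k\sigma_k^{-2}\langle g_t,e_k\rangle^2\,dt\le M_1.
\]
Girsanov's theorem provides a probability measure $\mathbb Q$, equivalent to $\P$, under which $\tilde W=W+\int_0^\cdot g_t\,dt$ has the law of $W$. It satisfies $\E_{\mathbb Q}[(d\P/d\mathbb Q)^2]\le e^{M_1}$. Let $\tilde\theta$ be the solution with datum $\phi$ and noise $\tilde W$. We have
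\[
F(\theta+\ell\zeta,\theta+\ell\zeta)-F(\theta,\theta)=\ell\,F(2\theta+\ell\zeta,\zeta).
\]
The product rule, applied to each Fourier mode, therefore shows that $\theta+\ell\zeta$ solves the equation for $\tilde\theta$ on $[0,\tau]$. By uniqueness and $\ell(t_*)=0$ we get $\tilde\theta_{t_*}=\theta_{t_*}$ on $\{\tau=t_*\}$.

The measure $\nu(D)=\P(\tau=t_*,\ \theta_{t_*}\in D)$ does not depend on $\phi$ and has mass at least $1/2$. The Cauchy--Schwarz inequality gives, for every Borel set $D$,
\[
\nu(D)^2\le\P(\tilde\theta_{t_*}\in D)^2\le e^{M_1}\,\mathbb Q(\tilde\theta_{t_*}\in D)=e^{M_1}P_{t_*}(\phi,D).
\]
Put $\delta=e^{-M_1}/16$. If $\nu(D)\ge1/4$, then $P_{t_*}(\phi',D)\ge\delta$. Otherwise $\nu(D^c)\ge1/4$ and $P_{t_*}(\phi,D)\le1-\delta$. In both cases $P_{t_*}(\phi,D)-P_{t_*}(\phi',D)\le1-\delta$. The assertion follows because Markov kernels do not increase total variation distances.
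\end{proof}

\begin{theorem}\label{thm:mix}
Work in the setting of Subsection~\ref{sec:setting}, assume that $\inf_k|\sigma_k|>0$, and let $q>4/s$ be even. Then
\begin{enumerate}[(i)]
\item the semigroup $(P_t)_{t\ge0}$ has exactly one invariant probability measure $\mu$ and
\item there are $C,c>0$, which also depend on $(\sigma_k)$, such that for all $\phi\in\cC^{-s}$ and $t\ge0$
\[
\|P_t(\phi,\cdot)-\mu\|_{\mathrm{TV}}\le Ce^{-ct}\bigl(1+V_q(\phi)^q\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Put $U=V_q^q$. By \eqref{eq:lyapunov} there is $t_1\ge1$ with $P_{t_1}U\le\frac12U+C$. The sublevel sets of $U$ are bounded in $\cC^{-s}$ by Lemma~\ref{lem:V}(ii). Lemma~\ref{lem:small} thus shows that Proposition~\ref{prop:harris} applies to $P_{t_1}$. Every invariant measure of the semigroup is invariant for $P_{t_1}$, and one exists by Corollary~\ref{cor:invariant}. This proves (i), and it proves (ii) for multiples of $t_1$. The left side in (ii) is nonincreasing in $t$, so (ii) holds for all $t$.
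\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Stochastic SQG equations}

\begin{cor}\label{cor:sqg}
Let $\alpha\in(1,2]$, $\sigma\in(0,\infty)$, and $\gamma<\min\{3\alpha/2-2,\ (\alpha-1)/2\}$, let
\[
\max\{0,\ 1+\gamma-\alpha/2\}<s<\min\{\alpha-1,\ 1/2\},
\]
and let $W$ be $\sigma\Lambda^\gamma$ applied to a cylindrical Wiener process on the mean-zero functions in $L^2(\T^2)$. Then
\begin{enumerate}[(i)]
\item the conclusions of Theorem~\ref{thm:main} and Corollary~\ref{cor:invariant} hold for \eqref{eq:sqg} and
\item if $\gamma\ge0$, then the conclusions of Theorem~\ref{thm:mix} hold for \eqref{eq:sqg}.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:sqg}]
The condition on $\gamma$ says that the interval for $s$ is nonempty. In Subsection~\ref{sec:setting} take
\[
m(\xi)=(1-\psi(2\xi))\,\frac{\xi^\perp}{|\xi|},\qquad\sigma_k=\sigma|k|^\gamma,\qquad M=\sigma,\qquad s_0=\max\{0,\ 1+\gamma-\alpha/2\}.
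\]
The symbol $m$ has the required properties, and $\cR=\nabla^\perp\Lambda^{-1}$ on mean-zero periodic functions. If $\gamma\ge0$, then $\inf_k|\sigma_k|=\sigma>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
For $\alpha\in(4/3,2]$ the value $\gamma=0$ is admissible in Corollary~\ref{cor:sqg}, which gives (ii)--(iv). Item (i) is Lemma~\ref{lem:bilinear} with $r_1=r_2=s$ and $\mathcal N(f)=F(f,f)$.
\end{proof}

\begin{remark}
The inequality $\gamma<3\alpha/2-2$ is the condition of subcriticality for this noise. For $\alpha\in(1,3/2]$ it implies $\gamma<(\alpha-1)/2$. In that range Corollary~\ref{cor:sqg}(i) therefore covers every subcritical value of $\gamma$.
\end{remark}

\subsection{Stochastic generalised SQG equations}

\begin{cor}\label{cor:gsqg}
Let $a\in[0,1]$. Then Corollary~\ref{cor:sqg} and Theorem~\ref{thm:intro} remain true with $\nabla^\perp\Lambda^{-1}$ replaced by $\nabla^\perp\Lambda^{a-2}$.
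\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:gsqg}]
The symbol $m(\xi)=(1-\psi(2\xi))\,\xi^\perp|\xi|^{a-2}$ also satisfies the assumptions of Subsection~\ref{sec:setting}, so the same proofs apply.
\end{proof}

For $a<1$ the subcritical range is larger than the range in Corollary~\ref{cor:gsqg}, and we do not treat the remaining part.

\end{document}
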